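\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\law}{\stackrel{\mathcal L}{\Longrightarrow}}

\begin{document}

\title{Limit theorems for the finite type invariants\\ of closed random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K_n$ be the polygon traced by an isotropic random walk in $\R^3$ conditioned to close after $n$ steps, for example an equilateral or Gaussian random polygon. When $v$ is a finite type knot invariant of order $k\ge3$ that is additive under connected sum,
\[
\frac{v(K_n)-Ev(K_n)}{n^{k/4}}\law\sigma^k\,\overline Z_W
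\]
as $n\to\infty$. Here $\sigma>0$ depends only on the step distribution, and $\overline Z_W$ is a nondegenerate Gaussian chaos built from the weight system $W$ of $v$ and the self-intersection local time of the Brownian bridge. The Casson invariant has variance of order $n\log n$ and is asymptotically normal. The linking number of two polygons, divided by $n^{1/4}$, has a mixed normal limit.
\end{abstract}

\section{Introduction}

Marcus and Rosen \cite{MR} prove that the $L^2$ modulus of continuity of the local times of a L\'evy process has mixed normal fluctuations. They expand its moments by Kac's formula, move a difference operator from each visit of the process onto a neighboring transition density, and attach a multigraph to each term. Only the graphs made of cycles of order two survive. In this paper we use this idea to find the limit laws of finite type (Vassiliev) invariants of closed random walks.

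Let $\mu$ be a rotation invariant probability measure on $\R^3$ such that
\begin{equation}
\int|x|^q\,\mu(dx)<\infty\quad\text{for all }q\ge-1,\qquad \int|x|^2\,\mu(dx)=3.\label{hyp}
\end{equation}
Set $p_t=\mu^{*t}$. For large $t$ this measure has a continuous density, also written $p_t$. Let $X=\{X_t,\,0\le t\le n\}$ be the walk with step distribution $\mu$, conditioned on $X_0=X_n=0$. That is, when $[0,n]$ is cut into intervals of lengths $g_e$, the increments $y_e$ of $X$ have the law
\begin{equation}
p_n(0)^{-1}\prod_e p_{g_e}(y_e)\qquad\text{on }\Big\{\sum_e y_e=0\Big\}.\label{kac}
\end{equation}
The polygon $K_n$ with vertices $X_t$ is almost surely a knot. The uniform measure on a sphere gives the equilateral random polygon and the normal distribution gives the Gaussian random polygon. These are the standard models of an ideal ring polymer.

Let $B$ and $B'$ be independent standard Brownian bridges in $\R^3$, with intersection local time
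\[
\alpha_z=\int_0^1\!\!\int_0^1\delta(B_s-B'_t-z)\,ds\,dt .
\]
Throughout, $\eta$ is a standard normal variable independent of $B$ and $B'$.

\begin{theorem}\label{t1}
There is a constant $\sigma\in(0,\infty)$, depending only on $\mu$, with the following property. If $K_n'$ is an independent copy of $K_n$, $z_n\ne0$ and $z_n/\sqrt n\to z\in\R^3$, then
\begin{equation}
\frac{\lk(K_n,K'_n+z_n)}{n^{1/4}}\law\sigma\sqrt{\alpha_z}\;\eta ,
\end{equation}
and all moments converge.
\end{theorem}

We recall some definitions from \cite{CDM}. A real valued invariant $v$ of oriented knots is extended to knots with transversal double points by the rule $v(K_\times)=v(K_+)-v(K_-)$. It has order $k$ if it vanishes on all knots with $k+1$ double points but not on all knots with $k$. Its value on a knot with $k$ double points is then a function $W(D)$ of the chord diagram $D$ of these points, called the weight system. We say that $v$ is additive if $v(K\#K')=v(K)+v(K')$. Every finite type knot invariant is a polynomial in additive ones. There are no invariants of order one, and the additive invariants of order two are the nonzero multiples of the Casson invariant.

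To describe the limit, let $m$ be a power of $2$ and cut the circle $[0,1]$ into $m$ equal \emph{blocks}. A \emph{square} $Q$ is the product of two distinct nonadjacent blocks, the earlier one first. Set
\[
\alpha(Q)=\iint_Q\delta(B_s-B_t)\,ds\,dt .
\]
Given $B$, let $\xi(Q)$, for all squares and all $m$, be centered jointly Gaussian variables with covariance $\alpha(Q\cap Q')$.

A \emph{pattern} $\pi$ is a set of squares, no two of whose blocks are equal or adjacent, in which each square has a label $0$, $1$ or $2$. We join the two blocks of a square by one chord if the label is $0$. We join them by two chords if the label is $1$ or $2$, with endpoints in the same order in both blocks for label $1$ and in opposite orders for label $2$. The resulting diagram $D(\pi)$ is required to have $k$ chords. Define
\begin{equation}
Z_m=\sum_\pi W(D(\pi))\prod_{Q\text{ of label }0}\xi(Q)\prod_{Q\text{ of label }1\text{ or }2}\frac{\alpha(Q)}4 .\label{Zm}
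\end{equation}

Our main result is the following.

\begin{theorem}\label{t2}
Let $v$ be an additive knot invariant of order $k\ge2$, and let $\sigma$ be the constant in Theorem \ref{t1}.
\begin{enumerate}
\item If $k=2$, then $cn\log n\le\Var v(K_n)\le Cn\log n$ for large $n$, where $0<c<C<\infty$, and
\begin{equation}
\frac{v(K_n)-Ev(K_n)}{\sqrt{\Var v(K_n)}}\law\eta .\label{cas}
\end{equation}
\item If $k\ge3$, then $Z_m-EZ_m$ converges in $L^2$ to a random variable $\overline Z_W$ that has a density, and
\begin{equation}
\frac{v(K_n)-Ev(K_n)}{n^{k/4}}\law\sigma^k\,\overline Z_W.\label{main}
\end{equation}
\item If $k\ge5$, then $Z_m$ converges in $L^2$ to a random variable $Z_W$, and $n^{-k/4}v(K_n)\law\sigma^kZ_W$.
\end{enumerate}
In each case all moments converge. The convergence in (\ref{main}) holds jointly for any finite set of additive invariants of orders at least three.
\end{theorem}

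Thus the limit laws are universal: the step distribution enters only through $\sigma$. This constant is obtained as the limit of the finite sums in (\ref{const}). We do not evaluate it, nor the asymptotics of the means when $k\le4$.

Limit laws for finite type invariants were first studied by Even-Zohar, Hass, Linial and Nowik \cite{EHLN}; see also the survey \cite{EZ}. In their petal model they find the limit law of the linking number and conjecture that an invariant of order $k$ has size $n^k$. They note that closed random walks are of a different nature, since the steps are short, that little has been proved about them, and that the dependence of the statistics on the model is not understood. Other rigorous work concerns grid diagrams \cite{BK}, two-bridge knots \cite{CV}, and polygons with independent vertices \cite{ABDKS,PML}.

For closed random walks it is known that $K_n$ is knotted with probability tending to one \cite{DPS,Diao}. The relation between linking and the number of contacts of two polymers is familiar in physics \cite{Dup}, as is the growth $E\lk^2\approx n^{1/2}$; see \cite{Marko} for scaling arguments and simulations, and \cite{PML} for further numerical work. We know of no earlier limit law for a finite type invariant of these polygons, and of no determination of the order of the variance of a finite type knot invariant.

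The connection with \cite{MR} is as follows. We straighten $K_n$ one dyadic scale at a time and write $v(K_n)$ as a sum over lists of crossing changes. A crossing change requires two arcs to be in contact, and it changes sign when either arc is reversed. It therefore behaves like a delta function with one difference operator for each arc. Expansions along a sequence of crossing changes go back to \cite{BL,BN}. The work here is to find one that is local, keeps the antisymmetry exactly, and removes small connected summands. We organize the resulting graphs by scales, as in the power counting of Feynman diagrams \cite{Hepp}. The normalization in (\ref{cas}) is the one found in \cite{JP} for the range of a three dimensional walk.

The expansion is stated in Section \ref{s2} and constructed in Section \ref{s5}. The central estimate is Lemma \ref{mom} in Section \ref{s3}. The theorems are proved in Section \ref{s4}, using lower bounds for two variances that are obtained in Section \ref{s6}.

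\section{Density estimates and an expansion of finite type invariants}\label{s2}

The lemmas in this section are proved in Section \ref{s5}. We always take $n$ large. The constants $c,C$ do not depend on $n$ or on the times involved.

\begin{lemma}\label{dens}
For each $q$ there are $t_0$ and $C$ such that for $t\ge t_0$ and $i=0,1,2$,
\begin{equation}
|\nabla^ip_t(x)|\le Ct^{-(3+i)/2}\big(1+|x|/\sqrt t\big)^{-q}.
\end{equation}
Moreover $t^{3/2}p_t(\sqrt t\,x)$ converges uniformly to the standard normal density.
\end{lemma}

We treat two cases together. In the \emph{knot case} the set of times $\TT$ is the circle $\mathbb Z/n\mathbb Z$, and $v$ is as in Theorem \ref{t2}. In the \emph{link case} $\TT$ consists of two such circles, declared to be at distance $n$. On the second circle $X$ runs through the vertices of $K_n'+z_n$, and $v$ is either $\lk$, with $k=1$, or $\lk^2$, with $k=2$. We write $v_n$ for the value of $v$. The time $0$ on a circle is its \emph{base point}.

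Let $P_j$ consist of the times $i2^j$, $0\le i<\lfloor n/2^j\rfloor$, on each circle. Define $j_*$ by $8\le n/2^{j_*}<16$ and set $P_*=P_{j_*}$. For $1\le j\le j_*$, a \emph{cell} of \emph{size} $2^j$ is a closed arc between consecutive points of $P_j$. Its \emph{marks} are the points of $P_{j-1}$ in it. A cell has three equally spaced marks, except for the last cell on a circle. That one ends at the base point, has three or four marks, and has length less than $2^{j+1}$.

A \emph{chord} is an unordered pair of cells of the same size, possibly equal. A \emph{history} $h$ is a multiset of at most $k$ chords. Cells are always counted with multiplicity. For $x\in(\R^3)^\TT$, let $\Delta_h(r)$ be the maximum of $|x_s-x_t|$ over marks $s,t$ of $h$ that lie on the same circle at distance at most $r$.

\begin{lemma}\label{exp}
There are a constant $A$ and functions $G_h$ on $(\R^3)^\TT$, with $|G_h|\le A$, such that
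\begin{equation}
v_n=\sum_hG_h(X)\qquad\text{a.s.},\label{expan}
\end{equation}
and the following hold.
\begin{itemize}
\item[(a)] $G_h$ depends only on the values of $x$ at the marks of $h$ and on $P_*$. It vanishes unless, for every chord of $h$,
\[
|x_s-x_t|\le A(1+\Delta_h(A\ell)),
\]
where $\ell$ is the size of the chord and $s,t$ are the first marks of its cells.
\item[(b)] Let $I$ be a cell of $h$, of size $\ell$, at distance more than $A\ell$ from $P_*$ and from the marks of all the other cells of $h$. Then $G_h$ changes sign when the values of $x$ at the endpoints of $I$ are exchanged.
\item[(c)] Suppose that the cells of a nonempty part $h'$ of $h$ lie in an arc of length $d\le n/A$, and that every other chord either has size more than $Ad$ or has both cells at distance more than $Ad$ from this arc. If $h'\ne h$, or in the link case, $G_h=0$. If $h'=h$, then $G_h$ depends only on the values of $x$ at the marks of $h$ and is invariant under translations and rotations.
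\end{itemize}
\end{lemma}

Note that in (b) the cell $I$ may lie inside a larger cell of $h$.

A \emph{single} is one chord $\{I,J\}$, and its \emph{feet} are $I$ and $J$. A \emph{double} consists of two chords $\{I,J\}$, $\{I',J'\}$, and its feet are the shortest arcs containing $I\cup I'$ and $J\cup J'$. In both cases we require that the feet avoid the base points and that their distance exceed $A$ times their lengths.

\begin{lemma}\label{fact}
There are bounded functions $\varphi_c$, for singles $c$, and $\psi^1_b,\psi^2_b$, for doubles $b$, that do not depend on $v$ or $n$ and have the following properties.
\begin{itemize}
\item[(a)] They depend only on the differences of $x$ between their own marks. They satisfy Lemma \ref{exp}(a), and Lemma \ref{exp}(b) with the base points in place of $P_*$.
\item[(b)] Let $h$ have $k$ chords and be a union of singles and doubles whose feet have length at most $d$ and mutual distances more than $Ad$. Then
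\begin{equation}
G_h=\sum_\tau W(D_\tau)\prod_c\varphi_c\prod_b\psi_b^{\tau(b)}.
\end{equation}
Here $\tau$ labels each double by $1$ or $2$, and $D_\tau$ is formed from the feet as $D(\pi)$ is formed from the blocks.
\item[(c)] The functions are unchanged when one foot, together with the values of $x$ on it, is shifted by a multiple of the largest size present. Reversing time on one foot exchanges $\psi^1$ and $\psi^2$.
\item[(d)] Fix $x$ at the endpoints of the two cells of $c$ and choose two values at each midpoint. For positions in general position, the mixed second difference of $\varphi_c$ is the linking number of the two resulting quadrilaterals.
\end{itemize}
\end{lemma}

\section{Moments of the terms in the expansion}\label{s3}

Fix $p$ and a set $T\subset\TT$ that contains the base points and whose points are at least $cn$ apart. A \emph{configuration} is a list $H=(h_1,\dots,h_p)$ of histories. We estimate three kinds of moments.
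\begin{itemize}
\item[(I)] In the knot case, $\EE(H)=E\prod_i(G_{h_i}-EG_{h_i})$.
\item[(II)] In the link case, or in the knot case with $k\ge5$, $\EE(H)=E\prod_iG_{h_i}$.
\item[(III)] Each $h_i$ is a single or a double with feet at least $cn$ apart, and $\EE(H)=E(f\prod_iF_i)$. Here $F_i$ is $\varphi_{h_i}$ or one of the $\psi^\tau_{h_i}$, and $f$ is a bounded function of the values of $X$ on $T$.
\end{itemize}
In (I) and (II) we take $T=P_*$ and $\gamma=pk/4$, and we discard the histories with $G_h\equiv0$. In (III) the total number of chords is fixed and is denoted by $4\gamma$.

Let $S$ be the union of $T$ and the marks of $H$. A \emph{scale} is a number $s=1,2,4,\ldots$ not exceeding $n$. Fix a large constant $\Lambda$. Call $s$ \emph{generic} if $\Lambda\le s\le n/\Lambda$ and no distance between points of $S$, rounded up to a power of $2$, lies in $[s/\Lambda,\Lambda s]$. All but boundedly many scales are generic.

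At a generic scale, being within distance $s$ is an equivalence relation on $S$. The marks of a cell either lie in one class, and then the cell and its chord are called \emph{small}, or lie in different classes, and then they are called \emph{large}. A \emph{site} is a class that contains a small cell. It is \emph{pinned} if it also contains a point of $T$ or a mark of a large cell, and \emph{free} otherwise. Let $\Gamma_s$ be the multigraph whose vertices are the sites and whose edges are the small chords. We use three statistics:
\begin{itemize}
\item $\rho(s)$ is the number of free sites minus the number of components of $\Gamma_s$ with no pinned site;
\item $\iota(s)$ is the number of free sites that contain only one cell;
\item $\chi(s)$ is, in case (I), the number of free sites that contain all the cells of one $h_i$ and no others. In cases (II) and (III), $\chi(s)=0$.
\end{itemize}
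With products taken over the generic scales, set
\begin{equation}
\omega_a(H)=\prod_s2^{-\frac32\rho(s)-a\iota(s)},\qquad w(H)=\prod_s2^{-\frac32\rho(s)-\frac16\iota(s)-\frac23\chi(s)}.\label{w}
\end{equation}

If $H$ is split into two lists $H'$ and $H''$, then
\begin{equation}
\omega_a(H')\omega_a(H'')\le C\omega_a(H),\qquad w(H')w(H'')\le Cw(H).\label{sub}
\end{equation}
Indeed, $\iota$ and $\chi$ are plainly subadditive. So is $\rho$, because it is the number of edges in a spanning forest of $\Gamma_s$ after all the pinned sites are identified.

Two kinds of components of $\Gamma_s$ are special. A \emph{two-cycle} consists of two free sites and two chords, both joining these sites. A \emph{couple} is a free site that contains all the cells of two of the $h_i$ and no others. A generic scale is \emph{critical} if every chord is small and $\Gamma_s$ consists of $b$ two-cycles and $b'$ couples, with $b/2+b'=\gamma$. Let $N(H)$ be the number of scales that are not critical. A \emph{break} is a maximal interval of such scales lying between two critical scales.

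Finally, let $\HH(R,\delta)$ be the set of configurations with $4\gamma$ chords that can be grouped into doubles whose feet have length at most $R$ and are at least $\delta n$ from each other and from $T$.

\begin{lemma}\label{mom}
We have $|\EE(H)|\le Cw(H)$. For all $N,i\ge0$,
\begin{equation}
\sum_{\substack{N(H)\ge N\\ H\text{ has }i\text{ breaks}}}w(H)\le C2^{-N/13}\,n^\gamma(\log n)^i.\label{sum}
\end{equation}
If the last break is required to be followed by fewer than $L$ critical scales, one factor $\log n$ may be replaced by $L$.

In case (I) with $k=2$, the number of couples increases across each break, so that $i\le p/2$. In all other cases there are no breaks, and for large $n$
\begin{equation}
\sum_{H}|\EE(H)|\le Cn^\gamma,\qquad\sum_{H\notin\HH(R,\delta)}|\EE(H)|\le C\big(R^{-1/13}+\delta^{1/13}\big)n^\gamma,\label{tail}
\end{equation}
with $C$ independent of $R$ and $\delta$.
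\end{lemma}

The proof uses two lemmas, proved in Subsections \ref{s31} and \ref{s32}. By a \emph{product over} $H$ we mean $\prod_iG_{h_i}$, with $T=P_*$, or a function $f\prod_iF_i$ as in (III).

\begin{lemma}\label{diff}
If $F$ is a product over $H$, then $E|F|\le C\omega_0(H)$ and $|EF|\le C\omega_{1/2}(H)$.
\end{lemma}

\begin{lemma}\label{cent}
In the knot case, split $H$ into $H_0,\dots,H_r$ and let $F_i=\prod_{h\in H_i}G_h$. Suppose that for $i\ge1$ the cells of $H_i$ lie in an arc of length $d_i$, at distance at least $g_i\ge\Lambda d_i$ from $T$, from the marks of $H_0$ and from the other arcs. Then
\begin{equation}
\Big|E\Big(F_0\prod_{i=1}^r(F_i-EF_i)\Big)\Big|\le C\omega_0(H)\prod_{i=1}^r\frac{d_i}{g_i}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mom}]
In cases (II) and (III) the first assertion follows from Lemma \ref{diff}. In case (I), expanding the product and using (\ref{sub}) gives $|\EE(H)|\le C\omega_{1/2}(H)$. Alternatively, apply Lemma \ref{cent} to the histories that are counted by $\chi$ at some scale, and expand the remaining factors. This gives $|\EE(H)|\le C\omega_0(H)\prod_s2^{-\chi(s)}$. The geometric mean of the two bounds, with weights $1/3$ and $2/3$, is $Cw(H)$.

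\medskip
The \emph{profile} of $H$ records the sizes of its cells, their grouping into chords and histories, and the rounded distances between all marks and points of $T$. It determines every $\Gamma_s$. To count the configurations with a given profile, place the cells in order of decreasing size. Suppose a cell has size $\ell$ and its first mark is at distance $d$ from the set consisting of $T$ and the marks already placed. Then it has at most $C(1+d/\ell)\le C\prod_{\ell\le s<d}2$ positions. At a generic scale $s$, the condition $\ell\le s<d$ holds only for the first cell placed in a free site. Therefore, if $u(s)$ is the number of free sites, the configurations with a given profile have total weight at most $C\prod_s2^{e(s)}$, where
\begin{equation}
e(s)=u(s)-\tfrac32\rho(s)-\tfrac16\iota(s)-\tfrac23\chi(s).
\end{equation}

We claim that
\begin{equation}
e(s)=\gamma\ \text{ if $s$ is critical},\qquad e(s)\le\gamma-\tfrac1{12}\ \text{ at other generic scales}.\label{gap}
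\end{equation}
Consider a component of $\Gamma_s$ with $r$ sites and $q\ge1$ chords. If it has a pinned site, it contributes at most $0$ to $e(s)$. Otherwise it contributes $(3-r)/2$, less its share of $\iota/6+2\chi/3$. For $r\ge3$ this is at most $0$. For $r=2$ it is $1/6$ if $q=1$, it is $1/3$ if $q=2$ and one chord is a loop, and it is at most $1/2$ if $q\ge3$. In all these cases the contribution is at most $q/4-1/12$. A two-cycle contributes exactly $q/4=1/2$.

It remains to consider a component consisting of one free site. There is none in case (III), and by Lemma \ref{exp}(c) there is none in the link case. In the knot case the same lemma shows that it is made of $j\ge1$ whole histories. In case (I) it contributes $1/3$ if $j=1$ and $1$ if $j\ge2$. In case (II) it contributes $1$, and $k\ge5$. So the contribution is at most $jk/4-1/6$, except for a couple when $k=2$, for which it equals $jk/4$.

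The numbers $q/4$ and $jk/4$ add up to a multiple of $1/4$ that is at most $\gamma$, and is less than $\gamma$ if some chord is large. This proves (\ref{gap}). Hence a profile with $N$ noncritical scales has total weight at most $C2^{-N/12}n^\gamma$.

\medskip
Next we count profiles. Let $s<s'$ be critical. Sites can only merge as the scale grows, and a site that carries a loop is not part of a two-cycle. So every couple at $s$ is a couple at $s'$. If no new couple appears, the partitions of $S$ at $s$ and $s'$ coincide, since each site of a two-cycle has exactly two cells. Then all the scales between $s$ and $s'$ are critical. Thus every break creates a couple, and couples occur at critical scales only in case (I) with $k=2$.

If there are $N$ noncritical scales and $i$ breaks, the set of noncritical scales can be chosen in at most $C(N+1)^{i+2}(\log n)^i$ ways. One factor $\log n$ may be replaced by $L$ if fewer than $L$ critical scales follow the last break. Every size and every nonzero rounded distance is within a bounded factor of a noncritical scale. So each choice gives at most $C(N+1)^C$ profiles. Summing over $N$ we get (\ref{sum}).

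In the cases without couples, if $N(H)<N$ there is a critical scale below $2^N$ and another above $2^{-N-1}n$, and they have the same sites. So $H\in\HH(2^N,2^{-N-1})$. This gives (\ref{tail}).
\end{proof}

\subsection{Proof of Lemma \ref{diff}}\label{s31}

Let $\nu$ be the number of circles. The points of $S$ cut $\TT$ into \emph{gaps} $e$, of lengths $g_e$. Let $y_e$ be the increment of $x$ over $e$. By (\ref{kac}),
\begin{equation}
EF=p_n(0)^{-\nu}\int F\prod_ep_{g_e}(y_e),\label{kac2}
\end{equation}
where $x$ is held fixed at the base points. Set
\[
M=\prod_e\big(1+|y_e|/\sqrt{g_e}\big),\qquad\theta_g(y)=g^{-3/2}\big(1+|y|/\sqrt g\big)^{-4}.
\]
We have $\Delta_h(A\ell)\le C\sqrt\ell\,M$. So by Lemma \ref{exp}(a), for some fixed $b$,
\begin{equation}
|F|\le CM^b\prod_{c}\ell_c^{3/2}\,\theta_{\ell_c}(x_{s_c}-x_{t_c}),\label{contact}
\end{equation}
where $c$ runs over the chords, $\ell_c$ is the size of $c$, and $s_c,t_c$ are the first marks of its cells. By Lemma \ref{dens}, $(1+|y|/\sqrt g)^bp_g(y)\le C\theta_g(y)$ for $g\ge t_0$. For $g<t_0$ the left side is a finite measure.

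Form a graph on $S$, with the base points identified, whose edges are the gaps and the pairs $\{s_c,t_c\}$. Give the edges the lengths $\lambda=g_e$ and $\lambda=\ell_c$. Build a spanning tree greedily, taking first the gaps shorter than $t_0$, which contain no cycle, and then the other edges in order of increasing length. Bound the kernel of each edge outside the tree by $C\lambda^{-3/2}$ and integrate the kernels of the tree edges. This gives
\begin{equation}
E|F|\le Cn^{3\nu/2}\prod_c\ell_c^{3/2}\prod_{\text{edges outside the tree}}\lambda^{-3/2}.\label{tree}
\end{equation}

Up to a bounded factor, each length $\lambda$ equals $\prod_{s<\lambda}2$. At a generic scale $s$, let $S$ have $J$ classes, let there be $L$ large chords, and let the edges of length at most $s$ form $\kappa$ components. There are $J+L$ edges longer than $s$, and $\kappa-1$ of them are in the tree. So the exponent of $2$ at scale $s$ in (\ref{tree}) is
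\[
\tfrac32\big(\nu+L-(J+L-\kappa+1)\big)=-\tfrac32\big((J-\nu+1)-\kappa\big).
\]
The last bracket is the size of a spanning forest of the graph of classes and small chords, with only the base points identified. It is therefore at least $\rho(s)$. This proves the first bound.

We record two variants for later use. The bound is unaffected if boundedly many points are added to $S$. It also holds for the unconditioned walk on an arc, even with any fixed power of $M$ inserted. In that case the factor $n^{3/2}$ and one long gap are both absent.

\medskip
For the second bound, let $D_I$ be the distance from a cell $I$ to $T$ and the marks of the other cells. Call $I$ \emph{isolated} if $D_I>\Lambda\ell_I$. Let $u_I$ be the increment of $x$ over $I$. Exchanging the values of $x$ at the endpoints of an isolated cell has three effects in (\ref{kac2}). It changes the sign of $F$, by Lemma \ref{exp}(b). It preserves the product of the two kernels inside $I$, since they are equal and symmetric. And it adds $u_I$ to the increments over the two adjacent gaps, whose lengths are at least $D_I$.

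Average (\ref{kac2}) over all these exchanges. Up to a constant, the product of the kernels of the gaps adjacent to isolated cells is replaced by
\[
\int\Big(\prod_I\frac{\partial}{\partial r_I}\Big)\prod_ep_{g_e}\Big(y_e+\sum_{I\text{ adjacent to }e}r_Iu_I\Big)\prod_Idr_I,
\]
where each $r_I$ runs over $[0,1]$. No kernel is differentiated more than twice. By Lemma \ref{dens}, the derivative in $r_I$ produces a factor $C|u_I|/\sqrt{D_I}\le CM(\ell_I/D_I)^{1/2}$.

The shifts in the arguments are removed with $(1+|y+u|)^{-q}\le(1+|y|)^{-q}(1+|u|)^q$. The resulting powers of $1+|u_I|/\sqrt{\ell_I}$ are absorbed by the kernels inside $I$, to which we apply Lemma \ref{dens} with a larger $q$. The proof of (\ref{tree}) now gives
\[
|EF|\le C\omega_0(H)\prod_{I\text{ isolated}}(\ell_I/D_I)^{1/2}\le C\omega_{1/2}(H).\qquad\square
\]

\subsection{Proof of Lemma \ref{cent}}\label{s32}

Fix $i\ge1$ and write $d=d_i$ and $g=\lfloor g_i/2\rfloor$. By Lemma \ref{exp}(c), $F_i$ is a rotation invariant function of the increments of $X$ in the $i$-th arc. Let $Y$ be the total increment over this arc and let $E^0$ denote expectation for the unconditioned walk. Define the signed measure
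\[
\lambda(dy)=E^0\big(F_i-EF_i\,;\,Y\in dy\big).
\]
By Subsection \ref{s31}, $\int(1+|y|/\sqrt d)^q\,|\lambda|(dy)\le C\omega_0(H_i)$ for any fixed $q$. Rotation invariance gives $\int y\,\lambda(dy)=0$.

By (\ref{kac}), $\int p_{n-d}\,d\lambda=0$. Since $p_{n-d}$ is even, Lemma \ref{dens} gives $|p_{n-d}(y)/p_{n-d}(0)-1|\le C|y|^2/n$. Hence $|\lambda(\R^3)|\le C\omega_0(H_i)\,d/n$. Taylor's formula to second order now yields
\begin{equation}
|\lambda*p_g(y)|\le C\omega_0(H_i)\,\frac dg\;g^{-3/2}\big(1+|y|/\sqrt g\big)^{-q}.\label{conv}
\end{equation}

Prolong the $i$-th arc forward by $g$. The prolonged arcs are disjoint and contain no time on which $F_0$ depends. In (\ref{kac2}) each of them acts as a single gap with kernel $\lambda*p_g$. By (\ref{conv}) and the proof of (\ref{tree}), the expectation in the lemma is at most $C\omega_0(H_0)\prod_i\omega_0(H_i)d_i/g_i$ in absolute value. Now use (\ref{sub}).\qed

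\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s4}

In the link case we cut each circle into $m$ blocks, and a square is the product of a block from each circle. The process $B$ is then understood to be $B'+z$ on the second circle, so that $\sum_Q\alpha(Q)=\alpha_z$.

We use the moment formula for Brownian intersection local times; see \cite{Rosen} and \cite[Chapter 2]{Chen}. Each $\alpha(Q)$ is the limit in every $L^p$ of its mollified versions. If $f$ is a bounded continuous function of finitely many values of $B$, then
\begin{equation}
E\Big(f\prod_{b=1}^r\alpha(Q_b)\Big)=\int_{Q_1\times\dots\times Q_r}\Phi_f(s_1,t_1,\dots,s_r,t_r)\,ds\,dt.\label{ilt}
\end{equation}
Here $\Phi_f$ is the density of $(B_{s_b}-B_{t_b})_{b\le r}$ at the origin, multiplied by the conditional expectation of $f$ given that this vector vanishes. These facts pass from Brownian motion to the bridge because, on any proper closed arc of the circle, the increments of the bridge have a bounded density with respect to those of Brownian motion.

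Say that a single or double \emph{belongs to} $Q$ if its feet have length at most $\sqrt n$ and the pair of their first points, divided by $n$, lies in $Q$. (Blocks are half open.) Set
\[
U_n(Q)=n^{-1/4}\sum_c\varphi_c,\qquad V^\tau_n(Q)=n^{-1/2}\sum_b\psi^\tau_b,
\]
where the sums are over the singles and doubles that belong to $Q$. These quantities are additive when $Q$ is subdivided.

\begin{lemma}\label{UV}
There are constants $\sigma\ge0$ and $\beta$, depending only on $\mu$, such that for each $m$
\[
\big(U_n(Q),V^1_n(Q),V_n^2(Q)\big)_Q\law\big(\sigma\xi(Q),\beta\alpha(Q),\beta\alpha(Q)\big)_Q,
\]
and all mixed moments converge.
\end{lemma}

\begin{proof}
Let $R$ be a power of $2$ and let $Y,Y'$ be independent unconditioned walks. For a function $\Psi$ of the values of $x$ on two feet, set $\kappa(\Psi)=\int E\Psi(Y,y+Y')\,dy$. Define
\begin{equation}
a_R=R^{-2}\sum_{(c,c')}\kappa(\varphi_c\varphi_{c'}),\qquad\beta_R=R^{-2}\sum_b\kappa(\psi^\tau_b).\label{const}
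\end{equation}
The first sum is over ordered pairs of singles that form a double, and the second is over doubles. In both, the feet have length at most $R$ and each foot is taken modulo shifts by multiples of $R$. The integrals converge absolutely by Lemma \ref{fact}(a). Time reversal preserves the law of the increments of $Y$, so by Lemma \ref{fact}(c) the number $\beta_R$ does not depend on $\tau$.

Consider a monomial with $p_0$ factors $U_n$ and $p_1$ factors $V_n^\tau$. Multiply it by a bounded continuous function $f$ of finitely many values $X_{\lfloor nt\rfloor}/\sqrt n$. Let $T$ consist of these times and the endpoints of the blocks. The expectation is $n^{-\gamma}\sum_H\EE(H)$, in case (III), with $\gamma=p_0/4+p_1/2$.

By (\ref{tail}) we may restrict the sum to $\HH(R,\delta)$, with an error of at most $C(R^{-1/13}+\delta^{1/13})$. For large $n$, each factor $V_n^\tau$ then supplies one of the $r=2\gamma$ doubles. The other doubles arise from a pairing of the factors $U_n$ in which paired factors have the same square. In particular nothing is left if $p_0$ is odd.

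Fix the pairing and the shapes of the doubles. Let $\Psi_1,\dots,\Psi_r$ be the corresponding functions $\varphi_c\varphi_{c'}$ or $\psi^\tau$, and let the feet of the $b$-th double start at $ns_b$ and $nt_b$. In (\ref{kac2}) use as variables the increments inside the feet, the displacement between the two feet of each double, and the positions, divided by $\sqrt n$, of each double and each point of $T$. All gaps outside the feet have length of order $n$. By Lemma \ref{dens} and dominated convergence,
\[
\EE(H)=n^{-3r/2}\Big(\Phi_f(s_1,t_1,\dots,s_r,t_r)\prod_b\kappa(\Psi_b)+o(1)\Big),
\]
uniformly in the positions of the feet. The sum over these positions is a Riemann sum of mesh $R/n$. Let $n\to\infty$ and then $\delta\to0$. By (\ref{ilt}), the upper and lower limits of the expectation are within $CR^{-1/13}$ of
\begin{equation}
a_R^{p_0/2}\beta_R^{p_1}\sum_{\text{pairings}}E\Big(f\prod_{b=1}^r\alpha(Q_b)\Big).\label{lim}
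\end{equation}

Applying this to $EU_n(Q)^2$ and $EV_n^\tau(Q)$, we see that $a_R$ converges to some $\sigma^2\ge0$ and $\beta_R$ converges to some $\beta$. Thus every such expectation converges to (\ref{lim}) with $\sigma^2$ and $\beta$ in place of $a_R$ and $\beta_R$.

Take a subsequential limit in law of the $U_n(Q)$ and $V_n^\tau(Q)$, jointly with $X_{\lfloor nt\rfloor}/\sqrt n$ for rational $t$. Since $f$ is arbitrary, the conditional moments of the limit given $B$ are those of $(\sigma\xi(Q),\beta\alpha(Q),\beta\alpha(Q))_Q$. Given $B$ this vector is Gaussian, so it is determined by its moments.
\end{proof}

The next lemma is proved in Section \ref{s6}.

\begin{lemma}\label{low}
For $v=\lk$ we have $\Var v_n\ge c\sqrt n$. In the knot case with $k=2$ we have $\Var v_n\ge cn\log n$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t1} and of Theorem \ref{t2} for $k\ge3$]
Call a history \emph{$m$-good} if, for some pattern, it consists of a single belonging to each square of label $0$ and a double belonging to each of the other squares. Write
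\begin{equation}
n^{-k/4}v_n=Y_{n,m}+Y'_{n,m},
\end{equation}
where $Y_{n,m}$ collects the $m$-good terms of (\ref{expan}). By Lemma \ref{fact}(b), for large $n$, $Y_{n,m}$ is the polynomial (\ref{Zm}) with $U_n(Q)$ in place of $\xi(Q)$, and $V_n^\tau(Q)$ in place of $\alpha(Q)/4$ for a square of label $\tau$. By Lemma \ref{UV}, $Y_{n,m}\law Y_m$ with all moments, jointly in $m$. Here $Y_m$ is (\ref{Zm}) with $\sigma\xi$ and $\beta\alpha$ in place of $\xi$ and $\alpha/4$.

For large $n$, every history in a configuration in $\HH(m,4/m)$ is $m$-good. So (\ref{tail}) with $p=2$ gives
\begin{equation}
\limsup_{n\to\infty}\Var Y'_{n,m}\le Cm^{-1/13}.\label{rem}
\end{equation}
In the link case, and for $k\ge5$, the same bound holds for $E(Y'_{n,m})^2$.

Since $Y_{n,m}-Y_{n,m'}=Y'_{n,m'}-Y'_{n,m}$, the sequence $Y_m-EY_m$ is Cauchy in $L^2$. By (\ref{rem}), $n^{-k/4}(v_n-Ev_n)$ converges in law to its limit. In the link case, and for $k\ge5$, the same is true without centering. The moments converge because, by (\ref{tail}), they are all bounded. Joint convergence for several invariants follows because all of them are approximated by polynomials in the same variables.

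For $v=\lk$ we have $Y_m=\sigma\sum_Q\xi(Q)$, which has the law of $\sigma\sqrt{\alpha_z}\,\eta$. Lemma \ref{low} shows that $\sigma>0$. This proves Theorem \ref{t1}.

To identify $\beta$, take $v=\lk^2$. Its weight system equals $2$ when both chords join the two circles. So $EY_m=4\beta E\alpha_z$, and this is the limit of $n^{-1/2}E\lk^2$. By Theorem \ref{t1} the limit is also $\sigma^2E\alpha_z$. Hence $\beta=\sigma^2/4$, and in the knot case $Y_m=\sigma^kZ_m$.

It remains to show that $\overline Z_W$ has a density. Given $B$, it lies in the sum of the Wiener chaoses of $\xi$ of orders at most $k$. The conditional variance of its component of order $k$ is the limit of
\begin{equation}
\sum_{\pi\text{ with all labels }0}W(D(\pi))^2\prod_{Q\in\pi}\alpha(Q),\label{top}
\end{equation}
which is nondecreasing in $m$. Fix such a pattern with $W(D(\pi))\ne0$. For Brownian motion, (\ref{ilt}) shows that $\prod_{Q\in\pi}\alpha(Q)>0$ with positive probability. Rescaled copies of this event in the intervals $[2^{-i-1},2^{-i}]$, $i\ge1$, are independent and equally likely. So one of them occurs almost surely, and by absolute continuity on $[0,1/2]$ this is also true for the bridge.

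Thus the limit of (\ref{top}) is almost surely positive. A nonconstant element of a finite sum of Wiener chaoses has a density \cite{Shi}. So $\overline Z_W$ has a density given $B$, and hence unconditionally.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2} for $k=2$]
The bounds on the variance follow from (\ref{sum}) and Lemma \ref{low}. In case (I), with $\gamma=p/2$, set
\[
\EE'(H)=\sum_{\text{pairings of }\{1,\dots,p\}}\ \prod_{\{i,j\}}\operatorname{Cov}(G_{h_i},G_{h_j}).
\]
Then $\sum_H\EE(H)=E(v_n-Ev_n)^p$ and $\sum_H\EE'(H)=E\eta^p\,(\Var v_n)^{p/2}$. By the method of moments it suffices to show that
\begin{equation}
\sum_H|\EE(H)-\EE'(H)|=o\big((n\log n)^{p/2}\big).\label{wick}
\end{equation}

By Lemma \ref{mom} and (\ref{sub}), both $|\EE(H)|$ and $|\EE'(H)|$ are at most $Cw(H)$. Fix $N$ and $L$. The configurations with fewer than $p/2$ breaks contribute $o((n\log n)^{p/2})$, and so do those whose last break is followed by fewer than $L$ critical scales. Those with $N(H)\ge N$ contribute at most $C2^{-N/13}(n\log n)^{p/2}$.

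In every remaining configuration the histories form $p/2$ couples at $L$ consecutive critical scales. So the couples lie in arcs as in Lemma \ref{cent}, with $d_j/g_j\le C2^{-L}$. Let $F_j$ be the product of the two centered factors in the $j$-th couple. Write $F_j=EF_j+(F_j-EF_j)$ and expand. Lemma \ref{cent}, linearity and (\ref{sub}) give
\[
\Big|\EE(H)-\prod_jEF_j\Big|\le C2^{-L}\omega_0(H).
\]
The product $\prod_jEF_j$ is one of the terms of $\EE'(H)$. Each of the other terms contains the covariance of two histories in different couples, and by the same lemma it is $O(2^{-L}\omega_0(H))$.

Since $\iota=\chi=0$ at critical scales, $\omega_0(H)\le2^{CN}w(H)$. So the upper limit of the left side of (\ref{wick}), divided by $(n\log n)^{p/2}$, is at most $C2^{-N/13}+C2^{CN-L}$. Let $L\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Proofs of Lemmas \ref{dens}--\ref{fact}}\label{s5}

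\begin{proof}[Proof of Lemma \ref{dens}]
We have $\widehat\mu(\lambda)=\int\frac{\sin(|x||\lambda|)}{|x||\lambda|}\,\mu(dx)$. By (\ref{hyp}) this is $1-|\lambda|^2/2+o(|\lambda|^2)$ near $0$, is less than $1$ in modulus for $\lambda\ne0$, and is $O(1/|\lambda|)$ at infinity. Hence $|\widehat\mu(\lambda)|\le(1+c|\lambda|^2)^{-1/2}$.

All derivatives of $\widehat\mu$ are bounded, and $|\nabla\widehat\mu(\lambda)|\le C|\lambda|$. So for $t\ge t_0\ge2q$, the derivatives of $\widehat\mu(\lambda/\sqrt t)^t$ of order at most $q$ are bounded by
\[
C(1+|\lambda|)^q\big(1+c|\lambda|^2/t\big)^{-t/4}\le C(1+|\lambda|)^q\big(1+c|\lambda|^2/t_0\big)^{-t_0/4}.
\]
Take $t_0$ large. Both assertions follow by Fourier inversion and dominated convergence.
\end{proof}

\subsection{Construction of the expansion}

\emph{Polygons with crosses.} A \emph{cross} is a pair of edges with endpoints $o\pm u$ and $o\pm u'$. We call these endpoints its \emph{tips} and $o$ its \emph{center}. The other vertices are \emph{ordinary}. We consider polygons, with at least eight edges in each component, in which each tip has an ordinary neighbor and no ordinary vertex is adjacent to two tips of the same cross. The \emph{coordinates} of such a polygon are the positions of its ordinary vertices and the vectors $o,u,u'$ of its crosses.

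The polygon is \emph{regular} if its edges are nondegenerate and meet only at the common vertices of consecutive edges and, for the two edges of a cross, at the center. A regular polygon is a singular knot or link, whose type is locally constant in the coordinates.

Outside a semialgebraic set of codimension two, a polygon that is not regular has exactly one extra double point, which is transversal and interior to two edges. The only point to check is that two different pairs of nonconsecutive edges, neither of them a cross, are simultaneously coplanar only in codimension two. The four endpoints of such a pair can be moved freely, so its coplanarity determinant is an irreducible polynomial. It suffices to show that the two determinants are not proportional.

The two sets of endpoints differ, since no component is a quadrilateral. Take a vertex that is in just one of them. If it is ordinary, move it alone. If it is a tip, move it together with a second tip of its cross that is not in the other set. This changes one determinant and not the other. It is impossible only when each set consists of three tips of one cross and the same fourth vertex. That vertex would be adjacent to two tips of the cross, which is excluded.

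\medskip
\emph{The motion.} We start from the polygon with vertices $x_t$ and deform it in stages $j=1,\dots,j_*$, each lasting a unit of time. At the start of stage $j$ the polygon has the \emph{original} vertices $x_t$, $t\in P_{j-1}$, and possibly some crosses and other \emph{added} vertices. Each added vertex is assigned to a double point, and each double point has a fixed \emph{anchor} in $\R^3$. The vertices indexed by $P_j$ cut the polygon into arcs, which we identify with the cells of size $2^j$.

Two adjacent cells form a \emph{closed pair} if they contain a double point, and contain both strands of every double point they meet. If there are closed pairs, the first one in a fixed order is \emph{selected}.

To \emph{launch} a coordinate at time $r_0$ from its current value $y_0$, we choose a target $y_1$ and a vector $\zeta$ uniform in the unit ball. The coordinate then follows the path
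\begin{equation}
y(r)=y_1+(1-\tau)^2(y_0-y_1)+\tau(1-\tau)\zeta,\qquad\tau=\frac{r-r_0}{1-r_0}.\label{path}
\end{equation}
All random choices are fresh and independent. The targets are as follows.
\begin{enumerate}
\item An original vertex with $t\in P_j$ has target $x_t$.
\item An added ordinary vertex, or a center, has a target uniform in the unit ball about its anchor. The vectors $u,u'$ have targets uniform in the unit ball about $0$.
\item The original vertices with $t\notin P_j$ have targets equally spaced on the segment joining the targets of the nearest vertices, on either side, that are not of this kind.
\item For the interior vertices of the selected pair, rules 1--3 are replaced by the following. Choose $a,a',a''$ uniformly in the unit ball about the anchor of its oldest double point. The first and last interior vertices have targets $a'$ and $a''$. All the others have target $a$, so that $u$ and $u'$ have target $0$.
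\end{enumerate}
All coordinates are launched at the start of a stage. If no pair is selected at its end, we delete the vertices in rule 3, which does not change the curve, and go on to the next stage.

\medskip
\emph{Branching.} Suppose two edges pass through each other. We may ignore this crossing and continue, or we may \emph{keep} it as a new double point. The anchor of a kept crossing is the point where it occurs. Its chord is the pair of cells containing the two edges. Its sign is $+1$ if the resolution just before the crossing is positive, and $-1$ otherwise.

To keep a crossing we insert four vertices on each of the two edges, at distances $\epsilon$ and $2\epsilon$ on either side of the point. Here $5\epsilon$ is the smaller of $1$ and the distance to the nearest vertex or other double point on that edge. The inner vertices are the tips of a new cross. If the edge belongs to an older cross, we insert four vertices on it in the same way about the old center, and its former tips become ordinary. The conditions on polygons with crosses are preserved, and an original vertex is never adjacent to a tip.

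We then launch anew all vertices of the two cells, endpoints included, and all vertices of the pairs selected just before and just after the crossing. A cross is always launched as a whole. The other coordinates continue on their paths.

A \emph{branch} is a list of at most $k$ successively kept crossings, all other crossings being ignored. Each is specified by its stage, its two edges, and the rank of its time among the roots of their coplanarity determinant. The sign of the branch is the product of the signs of its crossings, and its history is the multiset of their chords. It ends, and receives a \emph{value}, at the first of the following events.
\begin{itemize}
\item[(E1)] The $k$-th crossing is kept. The value is $W(D)$, where $D$ is the chord diagram of the double points.
\item[(E2)] A stage ends with a selected pair. The value is $v$ of the polygon at times $r$ close to $1$, which is computed below.
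\item[(E3)] Stage $j_*$ ends with no selected pair. The value is $v$ of the final polygon, or $0$ if it is not regular.
\end{itemize}

In (E2) the vertices with target $a$ shrink to the point $a$, which almost surely lies on no other part of the limiting curve. So for $r$ near $1$ the polygon is a connected sum $K'\#K''$, where $K'$ carries the double points of the selected pair. Magnify the picture about $a$ by $(1-\tau)^{-1}$. By (\ref{path}), the coordinates of $K'$ converge to their vectors $\zeta$, and its two outer edges converge to rays in the directions $a'-a$ and $a''-a$. This limit is almost surely regular. So the type of $K'$ depends only on the combinatorics and the random choices, and not on $x$.

Additivity gives $v(K'\#K'')=0$ if $K''$ also has a double point, and $v(K'\#K'')=v(K')$ if it has none. We take this as the value in (E2). The same computation shows that $W$ vanishes on a diagram whose chords split into two nonempty sets lying on disjoint arcs. In the link case, $v$ vanishes as soon as both strands of some double point are on the same component. So all branches with such a double point, and in particular those ending by (E2), have value $0$.

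\medskip
Let $G_h(x)$ be the expectation, over the random choices, of the sum of sign times value over the branches with history $h$. This makes sense for every $x$. We count a branch whenever each listed pair of edges does cross at the listed time, this time is a simple root, and the crossing point is not an endpoint or the center of a cross on either edge. No condition is placed on the other edges.

\subsection{Proofs of Lemmas \ref{exp} and \ref{fact}}

\begin{proof}[Proof of Lemma \ref{exp}]
By rotation invariance the vertices $X_t$ are almost surely in general position. Fix them and fix a branch. Every coordinate involved in one of its crossings has been launched anew. So, given the variables that determine these crossings and the current launch positions, the vectors $\zeta$ now in use are independent and uniform. At each time after the last launch and before the end of the stage, (\ref{path}) is an invertible affine function of these vectors.

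By the parametric transversality theorem, the path almost surely avoids the set of codimension two described above and meets the rest of the nonregular set transversally. It does so finitely often, since the determinants are nonzero polynomials in $r$. The targets in rule 2 have densities, so the polygon at the end of a stage with no selected pair is almost surely regular.

The relation $v(K_\times)=v(K_+)-v(K_-)$ now shows that $v$ of the polygon just after the last crossing of a branch equals the value of the branch, plus the signed sum of the same quantities for its extensions by one crossing. Iterate this from the empty branch, for which the quantity is $v_n$, and take expectations. This gives (\ref{expan}).

Each cell has boundedly many edges and each determinant has degree at most six in $r$. So a history has boundedly many branches. Their values are bounded, since polygons with boundedly many edges represent finitely many singular knots or links. Hence $|G_h|\le A$.

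\medskip
(a) The motion of a cell is determined by the values of $x$ at its marks, the random choices, and the earlier crossings of the branch. The final value depends in addition only on the values of $x$ on $P_*$. This proves the first statement.

For the second, let $I$ be a cell of $h$ of size $\ell$. By (\ref{path}), during its stage the vertices of $I$ stay within a bounded distance of the convex hull of the following points: the values of $x$ at the marks of $I$, and the anchors of the earlier double points that have a strand in $I$ or in an adjacent cell. The chord of such a double point has a mark within distance $4\ell$ of the first mark of $I$. By induction on the number of crossings, the anchor of a crossing of size $\ell$ is therefore within $C(1+\Delta_h(4\ell))$ of the values of $x$ at the first marks of both of its cells.

\medskip
(b) Consider the stage at which $I$ is used. No other strand of a double point is near $I$ in time. So neither $I$ nor a neighboring cell belongs to a selected pair, and $I$ consists of two edges until its crossing occurs.

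Exchange the values of $x$ at the endpoints of $I$, and also their vectors $\zeta$. The two edges then perform the same motion with the opposite orientation. The crossing takes place at the same time and point, so it has the same anchor, and its sign is reversed.

During the rest of the stage the exchange affects only the vertices of $I$ and of the two neighboring cells. It does not affect the edge of the new cross that is outside $I$, because the coordinates $o,u,u'$ move separately. No other chord of $h$ uses these three cells. At the end of the stage the midpoint of $I$ is deleted, and the added vertices have reached targets that do not depend on the exchange.

At all other stages the exchanged values affect only cells that have an endpoint of $I$ as a mark. These cells are not in $h$, and the endpoints of $I$ are not in $P_*$. So the other crossings and the value of the branch are unchanged. Hence $G_h$ changes sign.

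\medskip
(c) The link case was dealt with in the construction. In the knot case let $j$ be the least integer with $2^j\ge d$. The given arc lies in two adjacent cells of size $2^j$. If a branch with history $h$ reaches the end of stage $j$, these cells form a closed pair, since all other double points kept so far are at distance more than $Ad$. So every such branch ends, by (E1) or (E2), no later than stage $j$. In particular there is no such branch if $h$ has a chord of size more than $Ad$.

Suppose $h'\ne h$. In (E1) the diagram splits into two parts on disjoint arcs. In (E2) the selected pair has length less than $8d$, so it does not contain all the double points. In both cases the value is $0$. If $h'=h$, the value does not involve $P_*$, and all the rules commute with translations and rotations.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fact}]
Let $\varphi_c$ be the expected signed number of branches with history $\{c\}$. Let $\psi_b^1$ be the expected signed number of branches with history $b$ whose two double points occur in the same order on both feet, and define $\psi_b^2$ in the same way for opposite orders. Because the feet are far apart, no closed pair exists up to the last of these crossings. So only rules 1--3 are used, and only on the feet. The proof of (a) is that of Lemma \ref{exp}(a) and (b).

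In (b), again no closed pair exists before the $k$-th crossing. Keeping a crossing of one single or double launches no vertex of another. So a branch with history $h$ is the same as a choice of one branch for each single and each double, with all the crossings arranged in order of time. These branches are governed by independent random choices, and ties have probability zero. Their signs multiply, and the value is $W(D_\tau)$.

Rules 1--3 and the rule for inserting vertices are invariant under the shifts in (c) and under reversal of a foot. Reversal changes the signs of both crossings of a double and reverses their order on that foot. This proves (c).

For (d), run the two choices of each midpoint with the same vectors $\zeta$. Both choices have the same target, so each quadrilateral is deformed into a segment traversed twice. The mixed difference of the crossing counts is the signed number of crossings between the two quadrilaterals during this deformation. It equals their initial linking number, since the final one is $0$.
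\end{proof}

\section{Proof of Lemma \ref{low}}\label{s6}

Given the values of $X$ on $P_1$, the portions of $X$ inside different cells of size $2$ are independent. Let $E_I$ integrate out the interior of such a cell $I$. For a nonempty set $\mathcal I$ of these cells, consider the Hoeffding component
\[
v_{\mathcal I}=\prod_{I\in\mathcal I}(1-E_I)\prod_{I\notin\mathcal I}E_I\;v_n .
\]
These components are centered and orthogonal, so $\Var v_n\ge\sum_{\mathcal I}Ev_{\mathcal I}^2$.

Let $\mathcal I$ consist of $2k$ cells that avoid the base points and are more than $2A$ apart. The midpoint of such a cell is a mark of no other cell and is not in $P_*$. So only histories whose cells are exactly those of $\mathcal I$ contribute to $v_{\mathcal I}$. For $c=\{I,J\}$ set $\varphi_c^\circ=(1-E_I)(1-E_J)\varphi_c$. By Lemma \ref{fact}(b), $v_{\mathcal I}=\varphi_c^\circ$ when $v=\lk$. In the knot case with $k=2$,
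\[
v_{\mathcal I}=W(D)\,\varphi^\circ_c\varphi^\circ_{c'},
\]
where $c,c'$ are the two interlaced chords on $\mathcal I$ and $W(D)\ne0$.

By Lemma \ref{fact}(d), $4\kappa((\varphi_c^\circ)^2)$ is the integral, over relative translations, of the mean square linking number of two independent random quadrilaterals. By rotation invariance their edges are almost surely in general position. A translation that pushes one edge through another changes the linking number by one, so it is nonzero on an open set of translations. Thus $\kappa((\varphi_c^\circ)^2)>0$. This integral remains positive when the increments inside the cells and the displacement between them are restricted to a large bounded set.

In the link case take $I$ and $J$ in the middle thirds of the two circles. By (\ref{kac2}) and the local limit statement in Lemma \ref{dens}, $E(\varphi_c^\circ)^2\ge cn^{-3/2}$. There are at least $cn^2$ such chords, which gives the first bound.

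In the knot case let $s$ be a scale with $C\le s\le n/20$. Take four cells whose three consecutive separations lie in $[s,2s)$. Restrict each of the two interlaced chords as above, and let their positions in space be within $\sqrt s$ of each other. In (\ref{kac}) the three separations each contribute at least $cs^{-3/2}$, and the relative position contributes a volume $cs^{3/2}$. The rest of the circle contributes at least $cp_n(0)$. Hence $Ev_{\mathcal I}^2\ge cs^{-3}$.

There are at least $cns^3$ such sets $\mathcal I$, so each scale contributes at least $cn$ to the variance. Summing over $s$ gives the second bound.\qed

\end{document}
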